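\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\lag}{lag}
\DeclareMathOperator{\mux}{mux}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Contr}{\mathsf{Contr}}
\newcommand{\UEOPL}{\mathsf{UEOPL}}
\newcommand{\PPAD}{\mathsf{PPAD}}

\title{The Complexity of $\Phi$-Equilibria in Concave Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

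\begin{document}
\maketitle

\begin{abstract}
A $\Phi$-equilibrium relaxes correlated equilibrium by allowing only the deviations in a prescribed set $\Phi$. In concave games, it can be computed in time polynomial in $\log(1/\eps)$ if the deviations are linear, and also if $\Phi$ has polynomial dimension and the utilities are quadratic. Whether this extends to all concave games and all sets of polynomial dimension has been open. The known evidence of hardness was a reduction from contraction fixed points.

We show that it does not extend. For every $\delta>0$, computing an $\eps$-approximate $\Phi$-equilibrium requires $\eps^{-1+\delta}$ queries, even with two players, one nontrivial deviation each, and dimension $O(\log^2(1/\eps))$. We match this bound with an algorithm whose running time is nearly linear in $1/\eps$, for any set of polynomial dimension and any number of players. For explicitly given games, we rule out polynomial time already for polynomial deviations of degree two, assuming subexponentially secure indistinguishability obfuscation and injective one-way functions. Both lower bounds hold for utilities whose Hessians are within an arbitrarily small relative error of a fixed matrix.
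\end{abstract}

\section{Introduction}

Correlated equilibria are easy to compute in explicit normal-form games and in many succinct ones~\cite{PR08}. This changes in \emph{concave games}~\cite{Rosen65}, where a strategy is a point of a convex set and each utility is concave in the player's own strategy. Anagnostides, Daskalakis, Farina, Golowich, Sandholm, and Zhang~\cite{ADFGSZ26} showed that finding a correlated equilibrium with prescribed polynomial support in such a game is $\PPAD$-hard.

The standard way around this is to restrict the deviations to a set $\Phi$~\cite{GJ03}. A sequence of works has pushed the range of efficient computation outward. Daskalakis et al.~\cite{DFFPS25} handled linear deviations, by an algorithm that applies to all concave utilities (see~\cite{ADFGSZ26}). Zhang et al.~\cite{Zhang25a} handled every set $\Phi$ of \emph{polynomial dimension}, such as the polynomial maps of a fixed degree, when the utilities are multilinear. This was extended in~\cite{ADFGSZ26} to quadratic utilities, and more generally to low-dimensional families of utilities. All of these algorithms run in time polynomial in $\log(1/\eps)$, where $\eps$ is the accuracy.

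The remaining case combines nonlinear deviations with general concave utilities. For this case,~\cite{ADFGSZ26} gave an algorithm polynomial in $1/\eps$, and a reduction from $\Contr$, the problem of finding the fixed point of a contraction in a given norm. That reduction gives limited evidence of intractability. We know of no superpolynomial lower bound for $\Contr$. Its best-known special case, the $\ell_\infty$ norm, has polynomial query complexity~\cite{CLY24}, and recent preprints solve it in quasipolynomial~\cite{SF26} and polynomial time~\cite{Fearnley26}. The authors of~\cite{ADFGSZ26} ask how $\Phi$-equilibria relate to these contraction problems, and whether stronger hardness holds.

\begin{question}\label{q:oracle}
When $\Phi$ has polynomial dimension, can a $\Phi$-equilibrium of a concave game be computed in time polynomial in $\log(1/\eps)$? If not, what is the right dependence on $\eps$?
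\end{question}

A negative answer might rest on a contrived deviation. Polynomial deviations are the main example, and they are fixed independently of the game.

\begin{question}\label{q:degree}
Up to what degree are polynomial deviations tractable in concave games?
\end{question}

\subsection{Our results}

We answer the first question unconditionally in the oracle model used by the algorithms above, and the second under a cryptographic assumption. Table~\ref{tab} summarizes the results.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c}
Deviations & Quadratic utilities & General concave utilities\\\hline
Linear & polynomial~\cite{DFFPS25} & polynomial~\cite{DFFPS25}\\
Degree two & polynomial~\cite{ADFGSZ26} & \textbf{cryptographically hard} (Theorem~\ref{th:crypto})\\
Polynomial dimension & polynomial~\cite{ADFGSZ26} & \textbf{$\eps^{-1\pm o(1)}$ queries} (Theorems~\ref{th:query} and~\ref{th:upper})
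\end{tabular}
\caption{Computing $\Phi$-equilibria with a constant number of players. ``Polynomial'' refers to the dimension and $\log(1/\eps)$. The last entry omits factors polynomial in the dimension. New results are in bold.}
\label{tab}
\end{table}

Call a game \emph{$\kappa$-nearly quadratic} if each player $i$ has a positive definite diagonal matrix $\Lambda$ such that
\[
(1-\kappa)\Lambda\preceq-\nabla^2_{x_i}u_i(x)\preceq(1+\kappa)\Lambda\qquad\text{at every profile }x.
\]
After rescaling coordinates, every best-response problem in such a game has condition number at most $(1+\kappa)/(1-\kappa)$. For $\kappa=0$ the game is quadratic, and the algorithm of~\cite{ADFGSZ26} applies. Our first result shows that any fixed $\kappa>0$ makes the problem exponentially harder.

\begin{introtheorem}\label{th:query}
Fix $\delta,\kappa\in(0,1/2]$. For every sufficiently small $\eps$, any randomized algorithm that finds an $\eps$-approximate $\Phi$-equilibrium with probability at least $1/2$ needs $\eps^{-1+\delta}$ queries in the worst case. This holds for symmetric two-player $\kappa$-nearly quadratic games on $[0,1]^d$ with $d=O(\log^2(1/\eps))$ and $\Phi_1=\Phi_2=\{\Id,f\}$, where $f$ and the utilities are $O(\log(1/\eps))$-Lipschitz in $\ell_\infty$.
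\end{introtheorem}

In terms of the dimension, the bound is $2^{\Omega(\sqrt d)}$. Contraction in any $\ell_p$ norm has polynomial query complexity~\cite{CLY24,HLSW25}, so $\Phi$-equilibria have no efficient black-box reduction to it. The exponent of $\eps$ in Theorem~\ref{th:query} is optimal, even in much greater generality.

\begin{introtheorem}[Informal version of Theorem~\ref{th:upperformal}]\label{th:upper}
In an $n$-player concave game of dimension $d$, with deviations of polynomial dimension, an $\eps$-approximate $\Phi$-equilibrium can be computed in expected time $\eps^{-1}\poly(n,d,\log(1/\eps))$.
\end{introtheorem}

We then turn to games given by programs. Let $\Phi^{(2)}$ be the set of all maps from the unit cube to itself whose coordinates are polynomials of degree at most two.

\begin{introtheorem}\label{th:crypto}
Assume subexponentially secure indistinguishability obfuscation and injective one-way functions (Assumption~\ref{ass}), and fix $\kappa\in(0,1/2]$. No randomized algorithm computes an $\eps$-approximate $\Phi^{(2)}$-equilibrium of a two-player $\kappa$-nearly quadratic game on the unit cube in time polynomial in the input length and $\log(1/\eps)$. This holds even if the output is only a polynomial-time sampler.
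\end{introtheorem}

Under this assumption, the answer to Question~\ref{q:degree} is therefore degree one. Neither lower bound restricts the support of the equilibrium. We do not prove $\UEOPL$-hardness, which~\cite{ADFGSZ26} proposed as a next step, and we do not settle the complexity of $\Contr$ itself.

\paragraph{Proof sketch.}
We hide a long sequence of labels $\sigma_0,\dots,\sigma_T$. Knowing one label gives access to the next label and to \emph{every earlier one}. A strategy stores a few labels as checkpoints, arranged like the digits of a counter. The deviation $f$ locates the next missing checkpoint and moves toward it.

We want the two players' gains from $f$ to have a positive sum at every profile that does not reveal $\sigma_T$. No distribution over such profiles can then be an equilibrium. There is a convex function that decreases along $f$, but we cannot use it as a cost, because minimizing it would reveal $\sigma_T$. Instead, each player's cost includes only the terms of this function that \emph{the opponent's} labels determine. The cost remains convex, and evaluating it reveals at most one new label.

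Now compare the two players. The one who is behind is rewarded for moving, since the opponent knows the label it is moving toward. The one who is ahead may lose. We scale the checkpoints so that all moves have comparable value and each reward greatly exceeds each loss.

For Theorem~\ref{th:crypto}, we add a coordinate for each gate of a circuit approximating $f$. A quadratic deviation moves every gate toward its correct value, and moves the counter much more slowly. Obfuscation supplies the sequence of labels.

\subsection{Further related work}

\paragraph{Correlated equilibria.}
Cheval et al.~\cite{CHPS26} place normal-form correlated equilibria of extensive-form games in $\PPAD$, and prove hardness under a quadratic support bound. That result and the $\PPAD$-hardness results of~\cite{ADFGSZ26} concern unrestricted deviations. Hart and Nisan~\cite{HN18} prove query lower bounds for correlated equilibria that grow with the number of players. The closest result to ours is the $\Contr$-hardness theorem of~\cite{ADFGSZ26}. From it we take the idea of giving two players the same deviation and adding their gains.

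\paragraph{Lines and cryptography.}
Our source problem is a variant of Sink-of-Verifiable-Line~\cite{AKV04,BPR15}. Storing checkpoints of such a line goes back to Bennett's pebbling~\cite{Bennett89}, which was used for total search problems in~\cite{AKV04,BPR15,HY17,FGMS20}. Our variant also allows random access to the past, so it needs its own hardness proof. That proof starts by cutting the line at a hidden point, as in~\cite{BPR15}, and uses punctured programs~\cite{SW14}. Batziou et al.~\cite{BFHS26} recently proved cryptographic hardness for Tarski fixed points.

\paragraph{Other ingredients.}
Encoding vertices by error-correcting codes follows Rubinstein~\cite{Rubinstein16}. Lemma~\ref{lem:gates} uses the averaging technique of Daskalakis, Goldberg, and Papadimitriou~\cite{DGP09}. Theorem~\ref{th:upper} combines the semi-separation framework of~\cite{DFFPS25,Zhang25a} and the orbit construction of~\cite{ADFGSZ26} with a sampling step.

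\section{Preliminaries}

\paragraph{Notation.}
We write $[N]=\{1,\dots,N\}$ and $\clip(z)=\min\{1,\max\{0,z\}\}$. The triangle inequality gives, for $0<r\le1/2$,
\begin{equation}\label{eq:conv}
y_k=\sum_{i<k}r^{k-i}z_i\ \text{ for all }k\quad\Longrightarrow\quad\|y\|_2\le2r\|z\|_2.
\end{equation}

\subsection{Concave games and computational model}

Player $i\in[n]$ has a convex compact strategy set $\mathcal X_i$, a utility $u_i$ with values in $[0,1]$ that is concave in $x_i$, and a set $\Phi_i$ of maps $\mathcal X_i\to\mathcal X_i$. A distribution $\mu$ over profiles is an \emph{$\eps$-approximate $\Phi$-equilibrium} if
\[
\E_{x\sim\mu}\big[u_i(\phi(x_i),x_{-i})-u_i(x)\big]\le\eps\qquad\text{for all }i\in[n],\ \phi\in\Phi_i.
\]
Our hard games are specified by one \emph{cost} $c(x,y)$, convex in $x$. The utilities are $u_1(x,y)=1-c(x,y)$ and $u_2(x,y)=1-c(y,x)$.

In the oracle model, a query evaluates a deviation, or a utility together with its gradient in the player's own strategy. Our lower bound also allows Hessian queries. In the explicit model, utilities and gradients are given by polynomial-time programs on rational inputs.

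\subsection{Rewindable lines}

\begin{definition}
A \emph{rewindable line} consists of labels $\sigma_0,\dots,\sigma_T\in\{0,1\}^\ell$ and the map
\[
P(t,\sigma,s)=\begin{cases}\sigma_s&\text{if }\sigma=\sigma_t\text{ and }s\le t+1,\\ \bot&\text{otherwise,}\end{cases}\qquad s,t\in\{0,\dots,T\}.
\]
The task is to find $\sigma_T$, given $P$ and $\sigma_0$.
\end{definition}

\begin{lemma}\label{lem:line}
If the labels are independent and uniform, an algorithm making fewer than $T$ queries to $P$ finds $\sigma_T$ with probability at most $T2^{-\ell}$.
\end{lemma}

\begin{proof}
Treat the output as a last query with $t=T$. Consider a modified oracle that answers the $i$th query by $\bot$ whenever $t\ge i$. Its first $i-1$ answers depend only on $\sigma_0,\dots,\sigma_{i-1}$. Hence the $i$th query has $t\ge i$ and $\sigma=\sigma_t$ with probability at most $2^{-\ell}$. If this never happens, the two oracles give the same execution and the output is wrong.
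\end{proof}

We use binary codes of constant rate that can be encoded, and decoded from a constant fraction of errors, in polynomial time~\cite{Spielman96}. Fix an absolute constant $\beta>0$, with $1/\beta$ an integer, such that the decoder corrects an $8\beta$ fraction of errors. The \emph{key} $a_t\in\{0,1\}^\lambda$ is the encoding of $(t,\sigma_t)$, where $\lambda=O(\ell+\log T)$.

\section{Query complexity of $\Phi$-equilibria}\label{sec:game}

Fix integers $b,m\ge1$, a rational $\kappa\in(0,1/2]$, and a rewindable line with $T=(b+1)^m-1$. We construct a game whose equilibria reveal $\sigma_T$.

\subsection{Strategies as counters}

A strategy $x\in[0,1]^d$, with $d=mb\lambda$, has $m$ \emph{levels} $x_1,\dots,x_m$. Level $k$ consists of $b$ \emph{registers} $x_{k,1},\dots,x_{k,b}\in[0,1]^\lambda$. For a register or a level $z$, we write $\|z\|=\|z\|_2/\sqrt\lambda$.

A word $u$ of length at most $m$ over $\{0,\dots,b\}$ has the value $\langle u\rangle=\sum_iu_i(b+1)^{m-i}$. By deleting trailing zeros, each $t\in[T]$ can be written uniquely as $\langle uj\rangle$ with a last digit $j\ge1$. We set $u(t)=u$ and $k(t)=|u|+1$, and assign to $t$ the register $x[t]=x_{k(t),j}$. Define
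\[
\rho_t(x)=\tfrac1\lambda\|x[t]-a_t\|_1\in[0,1].
\]
Since $a_t$ is a vertex of the cube, $\rho_t$ is affine on the cube. Its derivative in a direction $\xi$ has absolute value at most $\|\xi[t]\|$.

We say that $x$ \emph{shows} $t$ if $\rho_t(x)\le4\beta$. In that case, rounding $x[t]$ gives at most $8\beta\lambda$ errors, and decoding recovers $(t,\sigma_t)$. In particular, each register shows at most one position.

\paragraph{Reading the counter smoothly.}
Fix a $C^2$ piecewise polynomial $\chi:\R\to[0,1]$ with rational coefficients that equals $1$ on $(-\infty,2\beta]$ and $0$ on $[3\beta,\infty)$. Fix an integer $B$ with $B^2\ge2\sup|\chi''|$. Taylor's theorem and $1-\chi\ge0$ imply $|\chi'|\le B\sqrt{1-\chi}$.

For a word $u$ of length less than $m$, put $\chi_i=\chi(\rho_{\langle ui\rangle}(x))$ for $i\in[b]$, and $\chi_{b+1}=0$. Define
\[
p^u_j(x)=\chi_1\cdots\chi_j\,(1-\chi_{j+1}),\qquad \pi_{uj}(x)=\pi_u(x)\,p^u_j(x)\qquad(0\le j\le b),
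\]
with $\pi_u=1$ for the empty word. For each $k$, the numbers $(\pi_u)_{|u|=k}$ form a probability distribution that depends only on the first $k$ levels. Informally, the $k$th digit counts the leading registers of level $k$ that hold their keys.

The next bound is independent of $b$. This is what gives the optimal exponent in Theorem~\ref{th:query}.

\begin{lemma}\label{lem:pi}
Let $C=3B$. Let dots denote derivatives in a direction $\xi$, and put $S_k=\sum_{i\le k}\|\xi_i\|$. Then
\[
\sum_{|u|=k}|\dot\pi_u|\le CS_k,\qquad\sum_{|u|=k}|\ddot\pi_u|\le C^2S_k^2.
\]
\end{lemma}

\begin{proof}
Fix $u$ of length $k-1$ and write $p_j=p_j^u$. Each $p_j$ is multilinear in the $\chi_i$, and for $i<i'$,
\[
\sum_j\Big|\frac{\partial p_j}{\partial\chi_i}\Big|=2\prod_{l<i}\chi_l,\qquad
\sum_j\Big|\frac{\partial^2p_j}{\partial\chi_i\partial\chi_{i'}}\Big|=2\prod_{l<i}\chi_l\prod_{i<l<i'}\chi_l.
\]
We have $|\dot\chi_i|\le B\sqrt{1-\chi_i}\,\|\xi_{k,i}\|$ and $|\ddot\chi_i|\le B^2\|\xi_{k,i}\|^2/2$. For every $i_0\ge0$, Cauchy--Schwarz and a telescoping sum give
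\[
\sum_{i>i_0}|\dot\chi_i|\prod_{i_0<l<i}\chi_l\le B\|\xi_k\|\Big(\sum_{i>i_0}(1-\chi_i)\prod_{i_0<l<i}\chi_l\Big)^{1/2}\le B\|\xi_k\|.
\]
One application gives $\sum_j|\dot p_j|\le2B\|\xi_k\|\le C\|\xi_k\|$. Two applications, to the mixed terms, give $\sum_j|\ddot p_j|\le(B^2+4B^2)\|\xi_k\|^2\le C^2\|\xi_k\|^2$. The lemma follows by induction on $k$, using the product rule for $\pi_{uj}=\pi_up^u_j$.
\end{proof}

\subsection{A family of convex costs}

Set
\[
G=\frac{100}\beta,\qquad\theta=\frac{\kappa^2}{64\,G^2C^2\,b}.
\]
For $s\in[T+1]$, define
\[
Q_s(x)=\frac12\sum_{k=1}^m\theta^k\|x_k\|^2+G\sum_{t=1}^{\min\{s,T\}}\theta^{k(t)}\,\pi_{u(t)}(x)\,\rho_t(x).
\]
The second sum pulls each register toward the key selected by the levels above it, provided that the key has position at most $s$. Let $\Lambda$ be the Hessian of the first sum. It is diagonal, with entries $\theta^k/\lambda$ on level $k$.

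\begin{lemma}\label{lem:convex}
On the cube, $0\le Q_s\le1/2$ and $(1-\kappa)\Lambda\preceq\nabla^2Q_s\preceq(1+\kappa)\Lambda$.
\end{lemma}

\begin{proof}
Level $k$ contributes at most $\theta^kb(G+1/2)$, so $Q_s\le4Gb\theta\le1/2$.

For a direction $\xi$, put $z_k=\theta^{k/2}\|\xi_k\|$ and $y_k=\theta^{k/2}S_{k-1}$. Then $\|z\|_2^2=\xi^\top\Lambda\xi$, and $\|y\|_2\le2\sqrt\theta\|z\|_2$ by~\eqref{eq:conv}. Each $\rho_t$ is affine, and $\sum_j\|\xi_{k,j}\|\le\sqrt b\|\xi_k\|$. By Lemma~\ref{lem:pi}, the second derivative of the second sum has absolute value at most
\[
G\sum_k\theta^k\Big(bC^2S_{k-1}^2+2C\sqrt b\,S_{k-1}\|\xi_k\|\Big)
\le G\big(4C^2b\theta+4C\sqrt{b\theta}\big)\|z\|_2^2.
\]
Since $C\sqrt{b\theta}=\kappa/(8G)\le1$, this is at most $\kappa\|z\|_2^2$.
\end{proof}

We also need first derivatives. Suppose that $\xi$ is supported on the register $(k,j)$. By Lemma~\ref{lem:pi}, the terms of levels deeper than $k$ contribute at most $GCb\|\xi_{k,j}\|\sum_{l>k}\theta^l\le\frac14\theta^k\|\xi_{k,j}\|$. Hence
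\begin{equation}\label{eq:deriv}
\theta^{-k}\partial_\xi Q_s(x)=\frac{x_{k,j}^\top\xi_{k,j}}\lambda+G\sum_{|u|=k-1,\ \langle uj\rangle\le s}\pi_u(x)\,\partial_\xi\rho_{\langle uj\rangle}+e,\qquad|e|\le\tfrac14\|\xi_{k,j}\|.
\end{equation}
In particular,
\begin{equation}\label{eq:lip}
|\partial_\xi Q_s(x)|\le2G\theta^k\|\xi_{k,j}\|.
\end{equation}

\subsection{The deviation and the game}

We choose the checkpoint to work on by a random \emph{scan} of $x$. The scan keeps a word $u$, initially empty, and an index $j$, initially $1$. While $|u|<m$, it visits the position $t=\langle uj\rangle$ and does one of the following.
\begin{itemize}
\item With probability $\clip(2-\rho_t(x)/\beta)$, it \emph{passes}. If $j<b$, it increases $j$. Otherwise, it appends $b$ to $u$ and resets $j$ to $1$.
\item With probability $\clip(\rho_t(x)/\beta-3)$, it \emph{descends}. It appends $j-1$ to $u$ and resets $j$ to $1$.
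\item With the remaining probability, it \emph{stops} and outputs $t$.
\end{itemize}
If $u$ reaches length $m$, the scan outputs $\langle u\rangle+1$. Let $\nu(x)$ be the distribution of the output, which lies in $[T+1]$.

\begin{lemma}\label{lem:scan}
The scan has the following properties.
\begin{enumerate}
\item[(a)] If $t\le T$ and $\nu_t(x)>0$, then $\rho_t(x)>\beta$ and $\pi_{u(t)}(x)=1$. Distinct such positions have distinct registers.
\item[(b)] If $2\le t\le T$ and $\nu_t(x)>0$, then $x$ shows $t$ or $t-1$. If $\nu_{T+1}(x)>0$, then $x$ shows $T$.
\item[(c)] $\|\nu(x)-\nu(x')\|_1\le(2mb/\beta)\|x-x'\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing requires $\rho_t<2\beta$, where $\chi=1$. Descending requires $\rho_t>3\beta$, where $\chi=0$. So the scan follows a single route until it stops, and it visits each register at most once. Every word $u$ that it builds has $\pi_u=1$. If it stops at $t$, then $\beta<\rho_t<4\beta$, which gives (a) and (b) in this case.

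Suppose instead that it builds a full word $w$ and outputs $t=\langle w\rangle+1$. If $t\le T$, write $w=u\,(j-1)\,b\cdots b$ with $j\le b$. Then $t=\langle uj\rangle$, and the scan descended at $t$. This gives (a). If $t\ge2$, write $w=u'j'0\cdots0$ with $j'\ge1$. The scan passed at $\langle u'j'\rangle=t-1$, which gives (b).

For (c), there are at most $mb$ steps. At any position, the distributions of the step under $x$ and $x'$ differ by at most $(2/\beta)\|x-x'\|_\infty$ in $\ell_1$.
\end{proof}

Let $\xi^t(x)$ equal $a_t-x[t]$ in the register of $t$, and zero elsewhere. We define
\begin{equation}\label{eq:game}
g(x)=x+\sum_{t=1}^T\nu_t(x)\,\xi^t(x),\qquad
f(x)_k=x_k+\theta^{m-k}\big(g(x)-x\big)_k,\qquad
c(x,y)=\sum_{s=1}^{T+1}\nu_s(y)\,Q_s(x).
\end{equation}
Each register of $g(x)$ and of $f(x)$ is a convex combination of points of $[0,1]^\lambda$, so both maps preserve the cube. By Lemma~\ref{lem:convex}, the game with cost $c$ is $\kappa$-nearly quadratic. By Lemma~\ref{lem:scan}(c) and~\eqref{eq:lip}, the functions $g$, $f$, and $c$ are $O(mb)$-Lipschitz in $\ell_\infty$. Also,~\eqref{eq:lip} gives $\|\nabla_xc\|_2\le1$.

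Although the sums in~\eqref{eq:game} are exponentially long, few terms matter at any point.

\begin{lemma}\label{lem:eval}
Given $\sigma_0$, the values $g(x)$, $f(x)$, $c(x,y)$, $\nabla_xc(x,y)$, and $\nabla_x^2c(x,y)$ can be computed exactly with $O(m^2b^2)$ calls to $P$. On rational inputs this takes polynomial time.
\end{lemma}

\begin{proof}
Round and decode each register of $x$ and $y$, and check each resulting pair $(t,\sigma)$ by calling $P(t,\sigma,t)$. This finds all shown positions and their keys. At a position that is not shown, the scan descends with probability one, and $\chi(\rho_t)$ vanishes in a neighborhood of the strategy. We can therefore list $\nu(x)$ and $\nu(y)$, and evaluate any given $\pi_u$ and its derivatives. By Lemma~\ref{lem:scan}(b), one more call gives each key needed for $g$ and $f$.

The function $\pi_u$ vanishes near $x$ unless $\langle u\rangle=0$ or $x$ shows $\langle u\rangle$. This leaves at most $mb+1$ words of each length, and so $O(m^2b^2)$ relevant positions $t$ in total. The key $a_t$ is needed only if $t\le s$ for some $s$ in the support of $\nu(y)$. By Lemma~\ref{lem:scan}(b), we then hold $\sigma_s$ or $\sigma_{s-1}$, and one call to $P$ returns $\sigma_t$.
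\end{proof}

\subsection{The player who is behind gains}

For independent $t\sim\nu(x)$ and $s\sim\nu(y)$, let $\lag(x,y)=\Pr[t\le\min\{s,T\}]$.

\begin{lemma}\label{lem:gain}
Let $v=f(x)-x$. Then
\begin{align}
-v^\top\nabla_xc(x,y)&\ge\theta^m\big(100\lag(x,y)-\tfrac12\big),\label{eq:first}\\
c(x,y)-c(f(x),y)&\ge\theta^m\big(100\lag(x,y)-\tfrac32\big).\label{eq:gain}
\end{align}
\end{lemma}

\begin{proof}
Fix $t\le T$ with $\nu_t(x)>0$, and apply~\eqref{eq:deriv} to $\xi=\xi^t(x)$. The first term is at most $1/4$, because $z(a-z)\le1/4$ for $z\in[0,1]$ and $a\in\{0,1\}$. By Lemma~\ref{lem:scan}(a), only $u=u(t)$ can contribute to the sum. Since $\rho_t$ is affine and vanishes at $a_t$, we have $\partial_\xi\rho_t=-\rho_t(x)<-\beta$. Therefore
\[
-\theta^{m-k(t)}\,\partial_{\xi}Q_s(x)\ge\theta^m\big(100\cdot\mathbf 1[t\le s]-\tfrac12\big).
\]
Summing with weights $\nu_t(x)\nu_s(y)$ proves~\eqref{eq:first}.

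The vectors $\xi^t(x)$ that occur in $v$ lie in distinct registers, so
\[
v^\top\Lambda v\le\sum_{t\le T}\nu_t(x)^2\,\theta^{2m-k(t)}\le\theta^m.
\]
Taylor's theorem and $\nabla_x^2c\preceq2\Lambda$ now give~\eqref{eq:gain}.
\end{proof}

\begin{proposition}\label{prop:reveal}
Suppose that $f\in\Phi_1\cap\Phi_2$. In every $\theta^m$-approximate $\Phi$-equilibrium, the first player's strategy shows $T$ with probability at least $19/20$.
\end{proposition}

\begin{proof}
Unless $s=t=T+1$, one of $t\le\min\{s,T\}$ and $s\le\min\{t,T\}$ holds. If $x$ does not show $T$, Lemma~\ref{lem:scan}(b) therefore gives $\lag(x,y)+\lag(y,x)\ge1$. Let $q$ be the probability that $x$ does not show $T$. Adding the two equilibrium constraints for $f$ and using~\eqref{eq:gain}, we get $2\ge100q-3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:query}]
We may decrease $\kappa$ to make it rational. Write $\theta=1/(Ab)$, where $A$ depends only on $\kappa$. Choose a constant $b$ with $\log b/\log(Ab)\ge1-\delta/2$, and set $m=\lfloor\log(1/\eps)/\log(Ab)\rfloor$. Then $\eps\le\theta^m$ and
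\[
T\ge b^m\ge b^{-1}\eps^{-1+\delta/2}.
\]
Take uniform labels of length $\ell=\lceil\log_2T\rceil+2$. Then $d=mb\lambda=O(m^2)$.

Given an equilibrium algorithm, simulate its queries by Lemma~\ref{lem:eval}, sample a profile $(x,y)$ from its output, and decode $x[T]$. By Proposition~\ref{prop:reveal}, this finds $\sigma_T$ with probability at least $19/40>T2^{-\ell}$. By Lemma~\ref{lem:line}, the algorithm must make $\Omega(T/(mb)^2)$ queries. This exceeds $\eps^{-1+\delta}$ for small $\eps$.
\end{proof}

\section{Hardness for deviations of degree two}

We now assume that $P$ is given by a Boolean circuit. We prove the following reduction, and then show that its source problem is hard.

\begin{proposition}\label{prop:quadratic}
Fix a rational $\kappa\in(0,1/4]$. From a rewindable line with $T=2^m-1$, one can construct in polynomial time a $2\kappa$-nearly quadratic two-player game on a unit cube and a rational $\eps>0$ with the following property. A sample from any $\eps$-approximate $\Phi^{(2)}$-equilibrium yields $\sigma_T$, in polynomial time, with probability at least $19/20$.
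\end{proposition}

\subsection{Approximation by quadratic gates}

We use a single kind of gate,
\[
\mux(z_1,z_2,z_3)=z_1z_2+(1-z_1)z_3,
\]
which maps $[0,1]^3$ to $[0,1]$. On this cube, along a direction with entries at most $M$ in absolute value, its first derivative is at most $2M$ and its second is at most $4M^2$ in absolute value.

A \emph{mux circuit} is a sequence of gates $q_1,\dots,q_h$. Each argument of $q_i$ is an input coordinate, a rational constant in $[0,1]$, or the value $w_j$ of a gate $j<i$. Some gates are designated as outputs.

\begin{lemma}\label{lem:gates}
Let $g:[0,1]^d\to[0,1]^d$ be $L$-Lipschitz in $\ell_\infty$ and given by a polynomial-time program. For $\zeta\in(0,1)$, a mux circuit whose output is within $\zeta$ of $g(x)$ in $\ell_\infty$, for every $x$, can be built in time polynomial in the program size, $d$, $L$, and $1/\zeta$.
\end{lemma}

\begin{proof}
Assume $L\ge1$, and put $M=\lceil4L/\zeta\rceil$ and $J=\lceil4d/\zeta\rceil$. For each shift $j\in\{0,\dots,J-1\}$, consider the $M$ thresholds $(l+j/J)/M$ with $0\le l<M$. Let $\hat x_i$ be the fraction of them that lie strictly below $x_i$. Then $\|\hat x-x\|_\infty\le1/M$. Call the shift \emph{bad} if some $x_i$ is within $1/(3MJ)$ of one of its thresholds. At most $d$ shifts are bad.

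There is a circuit of AND and NOT gates, of polynomial size $H$, that maps the $dM$ comparison bits to the numbers $\lfloor Jg(\hat x)_i\rfloor$, each written in unary with $J$ bits. Implement AND by $\mux(z,z',0)$ and NOT by $\mux(z,0,1)$. Each gate at most doubles the largest error so far. It remains to approximate the comparison bits.

For a threshold $r$, compute $\mux(\frac12,x_i,1-r)=\frac12+\frac12(x_i-r)$, and repeatedly apply
\[
A(z)=3z^2-2z^3=\mux\big(z,\mux(z,1,z),\mux(z,z,0)\big).
\]
The map $A$ multiplies $z-\frac12$ by at least $11/8$ when $|z-\frac12|\le\frac14$. It also satisfies $A(z)\le3z/4$ for $z\le\frac14$, and $A(1-z)=1-A(z)$. For a shift that is not bad, $O(H+\log(MJ))$ applications therefore give every comparison bit to within $2^{-H}\zeta/4$.

Finally, for each coordinate, average the $J^2$ output bits of all shifts, using mux gates with constant first arguments. All gate values lie in $[0,1]$, so the total error is at most $L/M+1/J+\zeta/4+d/J\le\zeta$.
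\end{proof}

\subsection{Moving the gates into the strategy}

\begin{proof}[Proof of Proposition~\ref{prop:quadratic}]
Start from the game of Section~\ref{sec:game} with $b=1$. Apply Lemma~\ref{lem:gates} to the map $g$ in~\eqref{eq:game} with $\zeta=1/(4Gm)$, obtaining gates $q_1,\dots,q_h$. A new strategy is a pair $(x,w)\in[0,1]^{d+h}$. Define the gate errors
\[
e_i=w_i-q_i(x,w),\qquad E=\max_i|e_i|\le1.
\]
By induction, $w_i$ is within $(2^i-1)E$ of the true value of gate $i$ on input $x$. The vector $w_{\rm out}$ of output coordinates therefore satisfies
\begin{equation}\label{eq:out}
\|w_{\rm out}-g(x)\|_\infty\le\zeta+2^hE.
\end{equation}

\paragraph{The cost.}
Set $\tau=\kappa/16$ and $\omega_i=\tau^{2i}\theta^m/\lambda$ for $0\le i\le h$. Define
\[
\tilde c\big((x,w),(y,w')\big)=c(x,y)+\frac12\sum_{i=1}^h\omega_ie_i^2\in[0,1].
\]
Let $\tilde\Lambda$ be the diagonal matrix that extends $\Lambda$ by $\omega_1,\dots,\omega_h$. Its trace is at most $1$.

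For a direction $(\xi,\eta)$, put $z_0=(\xi^\top\Lambda\xi)^{1/2}\ge\sqrt{\omega_0}\|\xi\|_\infty$ and $z_i=\sqrt{\omega_i}|\eta_i|$. Let $r_i=\sum_{0\le j<i}\tau^{i-j}z_j$. The derivative bounds for mux give $\sqrt{\omega_i}|\dot q_i|\le2r_i$ and $\omega_i|\ddot q_i|\le4r_i^2$. The second derivative of the added term is
\[
\sum_{i=1}^h\omega_i\big((\eta_i-\dot q_i)^2-e_i\ddot q_i\big).
\]
By~\eqref{eq:conv}, it differs from $\sum_{i\ge1}z_i^2$ by at most
\[
\sum_i(4z_ir_i+8r_i^2)\le(8\tau+32\tau^2)\|z\|_2^2\le\kappa\|z\|_2^2.
\]
Together with Lemma~\ref{lem:convex}, this places the Hessian of $\tilde c$ in $(x,w)$ between $(1-2\kappa)\tilde\Lambda$ and $(1+2\kappa)\tilde\Lambda$.

\paragraph{The deviation.}
Set
\[
K=2^{h+1}Gm+2,\qquad\gamma=\frac{\omega_h}{2K^2},\qquad\alpha=\frac{\gamma\theta^m}4,\qquad\eps=\alpha\gamma\theta^m.
\]
These numbers have polynomial bit length. Let $\phi(x,w)=(x,w)+\alpha(\xi,\eta)$, where now
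\[
\xi_k=\gamma\,\theta^{m-k}(w_{\rm out}-x)_k,\qquad\eta_i=-\tau^{2(h-i)}e_i.
\]
The map $\phi$ has degree at most two. Each of its coordinates is a convex combination of two numbers in $[0,1]$. Hence $\phi\in\Phi^{(2)}$.

\paragraph{Bounding the gain.}
We differentiate $\tilde c$ along $(\xi,\eta)$. By~\eqref{eq:out}, level $k$ of $\xi/\gamma$ differs from level $k$ of $f(x)-x$ by at most $\theta^{m-k}(\zeta+2^hE)$ in each coordinate. So~\eqref{eq:first} and~\eqref{eq:lip} give
\[
-\xi^\top\nabla_xc(x,y)\ge\gamma\theta^m\big(100\lag(x,y)-1-2^{h+1}GmE\big).
\]
For the added term, we have $|\dot q_i|\le2\gamma+2\sum_{1\le j<i}\tau^{2(h-j)}|e_j|$ and $\sum_{i\ge1}\omega_i\le\theta^m$. Using~\eqref{eq:conv} with ratio $\tau^2$,
\begin{align*}
-\sum_i\omega_ie_i(\eta_i-\dot q_i)
&\ge\omega_h\|e\|_2^2-2\omega_h\sum_{j<i}\tau^{2(i-j)}|e_i||e_j|-2\gamma\theta^mE\\
&\ge\tfrac12\omega_hE^2-2\gamma\theta^mE.
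\end{align*}
In the sum of these two bounds, the terms involving $E$ are
\[
\tfrac12\omega_hE^2-\gamma\theta^mKE\ge-\frac{\gamma^2\theta^{2m}K^2}{2\omega_h}\ge-\frac{\gamma\theta^m}4.
\]
Thus $\tilde c$ decreases along $(\xi,\eta)$ at rate at least $\gamma\theta^m(100\lag(x,y)-5/4)$.

All entries of $(\xi,\eta)$ lie in $[-1,1]$, so the Taylor remainder for a step of size $\alpha$ is at most $\alpha^2\operatorname{tr}\tilde\Lambda\le\eps/4$. The gain from $\phi$ is therefore at least
\[
\eps\big(100\lag(x,y)-\tfrac32\big).
\]
This is~\eqref{eq:gain} with $\eps$ in place of $\theta^m$. As in Proposition~\ref{prop:reveal}, $x$ shows $T$ with probability at least $19/20$ in every $\eps$-approximate $\Phi^{(2)}$-equilibrium. Lemma~\ref{lem:eval} gives the programs for the utilities and their gradients.
\end{proof}

\subsection{Hard rewindable lines from obfuscation}

An \emph{indistinguishability obfuscator} is an efficient randomized map that turns a circuit into an equivalent one. The obfuscations of any two equivalent circuits of equal size must be computationally indistinguishable. We make the same type of assumption as~\cite{BPR15}.

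\begin{assumption}\label{ass}
There are a constant $c_0>0$, an indistinguishability obfuscator for polynomial-size circuits, and an injective one-way function $\mathsf W$ with the following security. For all large security parameters $\ell$, circuits of size $2^{\ell^{c_0}}$ break either primitive with advantage at most $2^{-\ell^{c_0}}$.
\end{assumption}

Such a one-way function gives length-doubling pseudorandom generators~\cite{HILL99} and \emph{puncturable} pseudorandom functions~\cite{GGM86,BW13}, with security of the same form. For a puncturable function $\mathsf F_K$ and any fixed point $t$, one can derive a key that evaluates $\mathsf F_K$ everywhere except at $t$. Given that key, $\mathsf F_K(t)$ remains indistinguishable from uniform.

\begin{proposition}\label{prop:io}
Under Assumption~\ref{ass}, there is a distribution over rewindable lines with $T=2^m-1$, samplable in time $\poly(m)$, on which every polynomial-size circuit family finds $\sigma_T$ with negligible probability.
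\end{proposition}

\begin{proof}
Choose $\ell=\poly(m)$ large enough that polynomial-size circuits have advantage at most $2^{-2m}$ against the obfuscator, against $\mathsf W$, and against a puncturable function $\mathsf F_K:\{0,\dots,T\}\to\{0,1\}^\ell$. Set $\sigma_t=\mathsf F_K(t)$. The instance consists of $\sigma_0$ and an obfuscation of $P$. All circuits below are padded to a common polynomial size.

Say that the adversary \emph{wins} if its output $\sigma$ is such that the given circuit does not return $\bot$ on $(T,\sigma,T)$. This is efficiently testable. We change the circuit in four steps, each of which changes the winning probability negligibly.

\emph{Step 1.} Let $\mathsf G:\{0,1\}^m\to\{0,1\}^{2m}$ be a pseudorandom generator, and draw $y\in\{0,1\}^{2m}$ uniformly. Make the circuit return $\bot$ whenever $s=t+1$ and $\mathsf G(t)=y$. Except with probability $2^{-m}$, the string $y$ has no preimage, and the circuit is equivalent to the original one.

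\emph{Step 2.} Replace $y$ by $\mathsf G(t^*)$ for a uniform $t^*\in\{0,\dots,T\}$. This is undetectable by the security of $\mathsf G$, since the whole experiment has size $\poly(m)$. At a cost of $2^{-m}$, assume $t^*<T$. Now a call with $t\le t^*$ never returns a label beyond $t^*$.

\emph{Step 3.} Draw $r\in\{0,1\}^\ell$ uniformly. For $t=t^*+1,\dots,T$ in order, change the label $\sigma_t$ from $\mathsf F_K(t)$ to $\mathsf F_K(t)\oplus r$. Each intermediate circuit needs only $r$ and the endpoints of the interval already changed. To justify one change, puncture $K$ at $t$ and hardwire $\sigma_t$, which preserves the function computed. Replace the hardwired value by a uniform string, and then by $\mathsf F_K(t)\oplus r$. Finally, remove the puncturing. The total loss over all $t$ is $O(2^m\cdot2^{-2m})$.

\emph{Step 4.} Remove $r$ from the circuit and store $\mathsf W(r)$ instead. Calls with $t\le t^*$ do not need $r$. On a call with $t>t^*$, compute $r'=\sigma\oplus\mathsf F_K(t)$, and return $\bot$ unless $\mathsf W(r')=\mathsf W(r)$. Otherwise, use $r'$ in place of $r$. Since $\mathsf W$ is injective, the function computed is unchanged.

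The final instance can be generated from $\mathsf W(r)$ without knowing $r$. A winning output $\sigma$ gives $r=\sigma\oplus\mathsf F_K(T)$, so the winning probability is negligible.
\end{proof}

Theorem~\ref{th:crypto} follows from Proposition~\ref{prop:io} and Proposition~\ref{prop:quadratic}, the latter applied with a rational parameter at most $\kappa/2$.

\section{An algorithm with optimal dependence on the accuracy}

We work with unit-cost arithmetic, as in~\cite{ADFGSZ26}. Each $\mathcal X_i$ contains the unit ball and has a separation oracle, and the total dimension is $d$. Supergradients of the utilities have norm at most $1$. Player $i$ has a feature map $\psi_i:\mathcal X_i\to\R^D$, given by an oracle, with $\|\psi_i\|_2\le R$ for some $R\ge1$. The set $\Phi_i$ consists of all maps $K_i\psi_i$ from $\mathcal X_i$ to itself with Frobenius norm $\|K_i\|_F\le R$, and it contains the identity. After rescaling the cube to $[-1,1]^d$, the games of Theorem~\ref{th:query} fit this model with $\psi_i(x)=(x,f(x))$.

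\begin{theorem}\label{th:upperformal}
For $\eps\in(0,1)$, there is a randomized algorithm that always outputs an $\eps$-approximate $\Phi$-equilibrium and runs in expected time $\eps^{-1}\poly(n,d,D,\log(R/\eps))$.
\end{theorem}

We use the ellipsoid algorithm for expected variational inequalities.

\begin{lemma}[\cite{Zhang25b}; see also~\cite{NOR10}]\label{lem:evi}
Let $\mathcal K\subset\R^N$ be the ball of radius $R'\ge1$ about the origin. Let $F:\mathcal K\to\R^N$ be any map, not necessarily continuous, with $\|F\|_2\le R'$. With $\poly(N,\log(R'/\eta))$ operations and evaluations of $F$, one can find a finitely supported distribution $p$ such that $\E_{K\sim p}\langle F(K),K'-K\rangle\le\eta$ for all $K'\in\mathcal K$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:upperformal}]
Let $\mathcal K$ be the ball of radius $R\sqrt n$ in the space of tuples $K=(K_1,\dots,K_n)$. Call $K$ \emph{valid} if each $K_i$ has norm at most $R$ and $K_i\psi_i$ maps $\mathcal X_i$ to itself. Wherever it is defined, let
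\[
\Gamma(K,x)=\sum_{i=1}^n\big[u_i(K_i\psi_i(x_i),x_{-i})-u_i(x)\big].
\]
We define $F(K)$ when it is first requested. Put $M=\lceil4n/\eps\rceil$. For each player, compute $z_i^0=0$ and $z_i^{j+1}=K_i\psi_i(z_i^j)$ for $j<M$, halting if the orbit leaves $\mathcal X_i$.

\emph{Case 1: some orbit leaves its set.} Suppose that $z_i^j\in\mathcal X_i$ and $z_i^{j+1}\notin\mathcal X_i$. The separation oracle gives a unit vector $a$ with $a^\top z_i^{j+1}\ge\max_{z\in\mathcal X_i}a^\top z\ge1$. Let $F(K)$ be $-a\,\psi_i(z_i^j)^\top$ in block $i$ and zero elsewhere. Then $\langle F(K),K'-K\rangle$ is nonnegative for valid $K'$, and it is at least $1$ for $K'=0$.

\emph{Case 2: all orbits stay inside.} Draw each $x_i$ independently and uniformly from $z_i^0,\dots,z_i^{M-1}$. Each player's gains telescope, so $\E\Gamma(K,x)\le n/M\le\eps/4$. Since $\Gamma\ge-n$, Markov's inequality gives $\Gamma(K,x)\le\eps/2$ with probability at least $\eps/(8n)$. Sample until such a profile $x^K$ is found. Let $F(K)$ be the supergradient of the concave function $\Gamma(\cdot,x^K)$ at $K$ given by the chain rule. For every valid $K'$,
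\begin{equation}\label{eq:cut}
\Gamma(K',x^K)\le\eps/2+\langle F(K),K'-K\rangle.
\end{equation}

In both cases $\|F(K)\|_F\le R\sqrt n$, and the evaluation takes expected time $\poly(n,d,D)/\eps$. Apply Lemma~\ref{lem:evi} with $\eta=\eps/(8nR^2)$, and let $q$ be the probability of Case 2 under $p$. Taking $K'=0$ gives $(1-q)-qnR^2\le\eta$, so $q\ge1/(4nR^2)$.

Output the distribution $\mu$ of $x^K$ for $K\sim p$ conditioned on Case 2. For valid $K'$, the terms from Case 1 are nonnegative, so~\eqref{eq:cut} gives
\[
\E_{x\sim\mu}\Gamma(K',x)\le\eps/2+\eta/q\le\eps.
\]
Choosing the identity for all players but one gives the equilibrium constraints.
\end{proof}

\section{Conclusions and future research}

For deviations of polynomial dimension in concave games, the optimal dependence on the accuracy in the oracle model is $\eps^{-1\pm o(1)}$. Under Assumption~\ref{ass}, polynomial time fails as soon as the deviations have degree two and the utilities are slightly nonquadratic.

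Two questions remain open. The first is whether $\Phi$-equilibria with a constant number of players are $\UEOPL$-hard. Our utilities need random access to earlier labels, which an ordinary line does not provide. The second is the complexity of $\Contr$ for general norms. Our cost $c(x,y)$ is not a function of $x-y$, so the construction does not give a contraction in any norm.

\end{document}
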